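\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\inj}{\operatorname{inj}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\cof}{\operatorname{cof}}
\newcommand{\W}{\mathcal{W}}

\title{Long-Time Existence for Bach Flow\\ on Closed Four-Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Bach flow is shown to exist for all time, in a suitable conformal gauge, for every initial metric on every closed four-manifold. That is, the equation $\partial_t g=B+fg$ always has a smooth solution $(g,f)$ of constant volume on $[0,\infty)$. Outside a set of times of arbitrarily small measure, $f$ is the usual gauge term $\frac1{12}\Delta S$. No symmetry, pinching or smallness is assumed, and the topology is never changed. The curvature grows no faster than $e^{c\sqrt t}$, and after rescaling every long-time limit is a complete Bach-flat manifold. The gauge is found by solving an obstacle problem for a conformal Monge--Amp\`ere equation.
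\end{abstract}

\section{Introduction}

On a four-manifold, the Bach tensor $B$ is a negative multiple of the gradient of the Weyl energy $\W=\int_M|W|^2\,d\mu$. This energy depends only on the conformal class, so it is nonincreasing along every solution to
\begin{equation}\label{flow}
\partial_t g=B+fg,\qquad g(0)=h,
\end{equation}
whatever the function $f$ may be. We refer to \eqref{flow} as Bach flow and to $f$ as its conformal gauge. The standard choice, due to Bahuaud and Helliwell \cite{BH1,BH2}, is
\begin{equation}\label{BH}
\partial_t g=B+\frac1{12}\Delta S\,g,
\end{equation}
with $S$ the scalar curvature. This equation preserves total volume and is well posed for a short time. Chen, Lu and Qing \cite{CLQ} choose $f$ instead so that the scalar curvature stays constant.

To use Bach flow in the search for canonical conformal structures, one needs to run it for all time from an arbitrary metric. The aim of this paper is to show that this can be done. The precise statements are Theorems~\ref{main} and~\ref{limits}. In brief, for every closed Riemannian four-manifold $(M,h)$ of volume one:
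\begin{itemize}\itemsep=0pt
\item equation \eqref{flow} has a smooth solution $(g,f)$ on $M\times[0,\infty)$ with $\Vol(g(t))=1$ for all $t$;
\item this solution satisfies \eqref{BH}, except on a locally finite union of time intervals whose total length is as small as we like;
\item the curvature and the inverse of the injectivity radius are at most $C\exp\big(c\sqrt{\W(h)\,t}\,\big)$, where $c$ is an absolute constant and $C$ depends on $h$;
\item along every sequence of times $t_i\to\infty$ and base points, the rescaled metrics subconverge smoothly to a complete Bach-flat four-manifold of finite Weyl energy.
\end{itemize}

The volume constraint is what gives the first statement its content. Without it, a short-time solution could be stretched over $[0,\infty)$ by time-dependent dilations. With it, the Cauchy--Schwarz inequality gives
\begin{equation}\label{L1}
\frac{d}{dt}\W=-4\int_M|B|^2d\mu\le-4\left(\int_M|B|\,d\mu\right)^2 .
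\end{equation}
The right side is conformally invariant, so no choice of $f$ can stall the flow. Different gauges do, however, produce different paths of conformal classes. We construct one gauge that works, and we do not claim that \eqref{BH} by itself is free of singularities.

To our knowledge, long-time existence was previously available only for special initial data. Helliwell \cite{He} proved it, and found the limiting behavior, on compact locally homogeneous products, extending \cite{DK,Ho}. Thompson \cite{Th} treated nilpotent groups, and Bahuaud, Guenther, Isenberg and Mazzeo \cite{BGIM} treated perturbations of hyperbolic space. For general data, Lopez \cite{Lo} showed that \eqref{BH} continues as long as the curvature is bounded. For the related gradient flows of quadratic curvature functionals, Bour \cite{Bo} and Streets \cite{St2} obtained long-time existence under pinching and noncollapsing hypotheses. These hypotheses serve to exclude concentration and collapse, and both phenomena have to be controlled here.

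Our approach is to work with a rescaled solution of bounded geometry, and to advance it by \eqref{BH} in steps of a fixed duration. A step taken at volume $V_j$ lasts for a time comparable to $1/V_j$ once the volume is normalized, so we need $\sum 1/V_j=\infty$. After each step the curvature bound has to be restored. Doing this with a global dilation would make $V_j$ grow geometrically. We restore it by a conformal change whose cost, at all but finitely many steps, is roughly
\[
\sqrt{V_{j+1}}\le\sqrt{V_j}+C\|B\|_{L^2}.
\]
The squares of the increments are summable because the Weyl energy is nonnegative. Hence $V_j$ grows at most linearly, which is just enough.

The conformal change has two parts. We first inflate the metric near the places where it has moved. This restores the upper curvature bounds, but creates negative curvature nearby. We then remove the excess negative curvature by solving an obstacle problem for $\det(P+2g)$, where $P$ is the Schouten tensor. The concavity of $\log\det$ ensures that this second change preserves the upper bounds. The divergence structure of the determinant gives an $L^2$ estimate that does not depend on the size of the manifold. The idea of slowing a critical flow by a conformal change appears, for harmonic maps from a fixed Riemann surface, in the work of Park \cite{Pa}. Monge--Amp\`ere equations for the Schouten tensor were studied by Viaclovsky \cite{Vi}. Our use of them was also guided by the canonical metrics of Kulkarni and Pinkall \cite{KP} and the constant curvature surfaces of Labourie \cite{La}.

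Section~\ref{flowsec} contains the short-time estimates for Bach flow. Section~\ref{confsec} collects facts about conformal changes and defines the class of metrics that the construction preserves. The obstacle problem is solved in Section~\ref{MAsec}, and the main theorems are proved in Section~\ref{mainsec}. Section~\ref{compsec} compares the results with those for other flows.

\section{The Bach tensor and Bach flow}\label{flowsec}

Throughout, $M$ is a closed connected four-manifold and $\Delta=g^{ij}\nabla_i\nabla_j$. A constant is \emph{absolute} if it depends on neither the manifold nor the metrics. The letters $C$, $c$ and $C_m$ denote positive constants that may change from line to line. We write $T*U$ for a linear combination of contractions of $T\otimes U$, and we use the pointwise norm
\[
|T|_2=|T|+|\nabla T|+|\nabla^2T| .
\]

The Schouten tensor is $P=\frac12\big(\Ric-\frac S6g\big)$ and its trace is $J=\frac S6$. With the conventions of \cite{He},
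\[
B_{jk}=\Delta P_{jk}-\nabla^l\nabla_kP_{jl}+P^{il}W_{ijkl}.
\]
The tensor $B$ is trace free and divergence free, it satisfies $B_{e^{2w}g}=e^{-2w}B_g$, and it equals $-\frac14\operatorname{grad}\W$. This gives the identity in \eqref{L1}. It also shows that if $\hat g(\tau)$ is a Bach flow with volume $V(\tau)$, then
\begin{equation}\label{normalize}
g=V^{-1/2}\hat g,\qquad t=\int_0^\tau\frac{d\tau'}{V(\tau')}
\end{equation}
defines a Bach flow $g(t)$ of volume one. On an interval where $\hat g$ solves \eqref{BH}, the volume is constant and $g$ solves \eqref{BH} too.

By the contracted Bianchi identity,
\[
B+\frac1{12}\Delta S\,g=\frac12\Delta\Ric-\frac16\nabla^2S+\Rm*\Rm .
\]
The variation of $\Rm$ in the direction $-2\Ric$ is $\Delta\Rm+\Rm*\Rm$, and the Hessian term is a Lie derivative of $g$. Hence, along \eqref{BH},
\begin{equation}\label{Rmevol}
\partial_t\Rm=-\tfrac14\Delta^2\Rm+\nabla^2\Rm*\Rm+\nabla\Rm*\nabla\Rm+\Rm*\Rm*\Rm .
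\end{equation}
In a trace free, divergence free direction $v$, the variations of $\Ric$ and $S$ are $-\frac12\Delta v+\Rm*v$ and $\Rm*v$. Taking $v=B$, and using conformal covariance for the gauge term, gives
\begin{equation}\label{Bevol}
\partial_tB=-\tfrac14\Delta^2B+\Rm*\nabla^2B+\nabla\Rm*\nabla B+\big(\nabla^2\Rm+\Rm*\Rm\big)*B .
\end{equation}

We also need DeTurck's trick in the form used in \cite{BH1}. Fix a background metric with connection $\nabla_0$ and Christoffel symbols $\Gamma_0$. Put $Y^k=g^{ab}(\Gamma-\Gamma_0)^k_{ab}$ and $X=\frac1{12}\nabla S-\frac14\Delta Y$. Then
\begin{equation}\label{DeTurck}
\mathcal D(g):=B+\frac1{12}\Delta S\,g+\mathcal L_Xg=-\frac14g^{ab}g^{cd}(\nabla_0^4)_{abcd}\,g+\text{terms of order at most three in }g ,
\end{equation}
so $\partial_tg=\mathcal D(g)$ is a strongly parabolic quasilinear system.

\subsection{Short-time estimates}

We use the following known results. The last two assertions extend work of Streets \cite{St1}.

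\begin{Theorem}[\cite{BH1,BH2,Lo}]\label{known}
Equation \eqref{BH} has a unique maximal smooth solution for each smooth initial metric on $M$. If the maximal time is finite, then the curvature is unbounded. If $|\Rm|\le1$ on $[0,T]$ with $T\le1$, then $|\nabla^m\Rm|\le C_mt^{-(m+2)/4}$ on $(0,T]$, where the $C_m$ are absolute.
\end{Theorem}

It is important that the length of a step depend on a curvature bound alone.

\begin{Lemma}\label{time}
For each $K>0$ there are $\delta>0$ and constants $C_m$ with the following property. If $|\Rm|\le K$ at $t=0$, then the solution to \eqref{BH} exists on $[0,\delta]$, and there
\[
\tfrac12g(0)\le g(t)\le2g(0),\qquad|\nabla^m\Rm|\le C_mt^{-m/4}\quad(m\ge0).
\]
\end{Lemma}

\begin{proof}
We first observe that if $|\Rm|\le\kappa\le1$ on $[0,T]$ with $T\le1$, then
\begin{equation}\label{linear}
|\nabla^m\Rm|\le C_m\kappa\,t^{-m/4}.
\end{equation}
Indeed, rescale $[t/2,t]$ parabolically to $[1/2,1]$ and pull back by an exponential map at the final time. By Theorem~\ref{known}, equation \eqref{Rmevol} becomes a homogeneous linear parabolic system for $\Rm$ whose coefficients are bounded with all their derivatives. Interior estimates give \eqref{linear}.

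By scaling, take $K=1$. We claim that for some absolute $N$ the solution exists and satisfies $|\Rm|\le N$ on $[0,N^{-3}]$. If not, Theorem~\ref{known} gives, for each large $N$, a solution with a first time $t_N\le N^{-3}$ at which $|\Rm|=N$ at some point $x_N$. Rescale so that $t_N$ becomes $1$. The maximum of the curvature is then $\kappa=Nt_N^{1/2}\le N^{-1/2}$. The tensor $T_N=\Rm/\kappa$ satisfies
\[
|T_N|\le1,\qquad|T_N(\cdot,0)|\le1/N,\qquad|T_N(x_N,1)|=1,\qquad|\nabla^mT_N|\le C_mt^{-m/4}.
\]

Pull back by the exponential map of $g(1)$ at $x_N$. By \eqref{linear}, we have $|\partial_tg|\le C\kappa t^{-1/2}$ and $|\partial_t\Gamma|\le C\kappa t^{-3/4}$. So the metrics converge to the Euclidean metric in $C^1_{\rm loc}(\mathbb R^4)$, uniformly for $t\in[0,1]$, and they converge smoothly for $t>0$. A subsequence of $T_N$ converges to a bounded solution $T$ of $\partial_tT=-\frac14\Delta^2T$ on $\mathbb R^4\times(0,1]$ with $|T(0,1)|=1$.

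Now multiply the components of \eqref{Rmevol} by a test function $\varphi$ and integrate by parts once. Since $|\nabla^3T_N|\le Ct^{-3/4}$, we obtain
\[
\left|\int\big(T_N(x,t)-T_N(x,0)\big)\varphi(x)\,dx\right|\le C_\varphi t^{1/4}.
\]
Hence $T(\cdot,t)\to0$ weakly as $t\to0$. Pairing with the biharmonic heat kernel shows that $T=0$, a contradiction.

The claim and \eqref{linear} give the derivative estimates. These imply $|\partial_tg|\le Ct^{-1/2}$, so the metrics are equivalent as stated once $\delta$ is small enough.
\end{proof}

\begin{Lemma}\label{Bach}
For each $m\ge10$ there is an integer $\ell(m)$ with the following property. In Lemma~\ref{time}, suppose also that $\inj\ge1/L$ and $|\nabla^i\Rm|\le L$ for $i\le\ell(m)$ at $t=0$. Then $|\nabla^i\Rm|\le C$ on $[0,\delta]$ for $i\le m$, and
\begin{gather}
\|B(t)\|_{H^5}\le C\|B(0)\|_{H^5}\qquad(0\le t\le\delta),\label{B1}\\
\|B(\delta)\|_{H^5}^2\le C\big(\W(g(0))-\W(g(\delta))\big).\label{B2}
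\end{gather}
Here $C$ depends only on $K$, $L$ and $m$. In particular, it does not depend on the volume.
\end{Lemma}

\begin{proof}
Solve $\partial_tg=\mathcal D(g)$ with $g(0)$ as background. The Schauder estimates used in the short-time existence proof are made in normal coordinate balls of a fixed size, so their constants depend only on the local geometry. Thus, for $\ell(m)$ large, the solution is bounded in $C^{m+2}$ on an interval $[0,\delta']$, where $\delta'$ and the bound depend only on $K$, $L$ and $m$. By uniqueness this solution is $g(t)$ up to diffeomorphisms. On $[\delta',\delta]$ the curvature bounds follow from Lemma~\ref{time}.

Next, differentiate \eqref{Bevol} up to five times and integrate by parts. The interpolation inequalities $\|\nabla^iB\|_{L^2}\le C\|\nabla^jB\|_{L^2}^{i/j}\|B\|_{L^2}^{1-i/j}$ hold with absolute constants, and they give
\[
\frac d{dt}\|B\|_{H^5}^2\le-c\|B\|_{H^7}^2+C\|B\|_{L^2}^2 .
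\]
Gronwall's inequality gives \eqref{B1}. Also $\|B\|_{H^5}^2\le C\|B\|_{H^7}^{10/7}\|B\|_{L^2}^{4/7}$, so Young's inequality gives $\frac d{dt}\big(t^4\|B\|_{H^5}^2\big)\le C\|B\|_{L^2}^2$. Integrating and using $\frac d{dt}\W=-4\|B\|_{L^2}^2$ proves \eqref{B2}.
\end{proof}

\subsection{Changing the gauge}

Bach flow can carry out any conformal change in an arbitrarily short time, with an arbitrarily small error. Fix a smooth function $\chi\colon[0,\infty)\to[0,1]$ that equals $0$ near $0$ and equals $1$ on $[\frac12,\infty)$.

\begin{Lemma}\label{transition}
Let $g_0$ be a metric and $u$ a smooth function on $M$. For all small $\zeta>0$ there is a smooth solution $g_\zeta$ to \eqref{flow} on $[0,\zeta]$ that starts at $g_0$ and satisfies \eqref{BH} near both endpoints. Moreover, for every $m$,
\[
\lim_{\zeta\to0}\ \sup_{t\in[0,\zeta]}\big\|g_\zeta(t)-e^{2\chi(t/\zeta)u}g_0\big\|_{C^m}=0 .
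\]
\end{Lemma}

\begin{proof}
Take $g_0$ as background, write $\chi=\chi(t/\zeta)$, and solve
\[
\partial_tq=e^{-2\chi u}\,\mathcal D\big(e^{2\chi u}q\big),\qquad q(0)=g_0 .
\]
By \eqref{DeTurck} this system is strongly parabolic, and it depends on $t$ and $\zeta$ only through the number $\chi\in[0,1]$. The $H^m$ energy estimates for such a system use only spatial derivatives of its coefficients, so they are uniform in $\zeta$. Hence $q$ exists on $[0,\zeta]$ for small $\zeta$, and $q$ and $\partial_tq$ stay bounded in each $C^m$ as $\zeta\to0$. In particular $q\to g_0$.

The metric $g=e^{2\chi u}q$ satisfies $\partial_tg=\mathcal D(g)+2(\partial_t\chi)u\,g$. Pulling back by the flow of $-X$ removes the Lie derivative and gives $g_\zeta$. Since $X$ is bounded in each $C^m$, these diffeomorphisms tend smoothly to the identity.
\end{proof}

\section{Conformal changes and admissible metrics}\label{confsec}

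If $\tilde g=e^{2w}g$, then $|\widetilde W|_{\tilde g}=e^{-2w}|W|_g$, and
\begin{equation}\label{conf}
\widetilde P=P-\nabla^2w+dw\otimes dw-\tfrac12|dw|^2g,\qquad e^{2w}\widetilde J=J-\Delta w-|dw|^2 .
\end{equation}

\begin{Lemma}\label{C2}
Suppose $|w|\le L$, $|P|\le L$ and $\widetilde P\ge-L\tilde g$. Then, pointwise and with $C=C(L)$,
\[
|\nabla w|\le C,\qquad|\nabla^2w|\le C\big(1+|\widetilde P|\big),\qquad|\widetilde W|_{2,\tilde g}\le C\big(1+|\widetilde P|\big)|W|_{2,g}.
\]
\end{Lemma}

\begin{proof}
By \eqref{conf}, the bounded function $y=e^{-w}$ satisfies $\nabla^2y\ge y(\widetilde P-P)\ge-Cg$. Along any unit speed geodesic, therefore, $y'(0)\le y(1)-y(0)+C$. This bounds $\nabla w$, and \eqref{conf} then bounds $\nabla^2w$. The last estimate holds because $\widetilde W=e^{2w}W$ and the two connections differ by a tensor that is linear in $dw$.
\end{proof}

The conformal factors produced later are controlled only in $C^2$. We regularize them in the manner of Greene and Wu \cite{GW}.

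\begin{Lemma}\label{mollify}
Suppose that $\inj(g)\ge1/L$, that $|\nabla^m\Rm|\le L_m$ for all $m$, and that $|w|_2\le L$. Then there is a smooth function $u$ such that
\[
|u-w|<1,\qquad\|u\|_{C^m}\le C_m\quad(m\ge0),\qquad\max|\Rm(e^{2u}g)|<\max|\Rm(e^{2w}g)|+1 .
\]
Each curvature is measured in its own metric, and the $C_m$ depend only on $L$ and the sequence $(L_m)$.
\end{Lemma}

\begin{proof}
Cover $M$, with bounded multiplicity, by normal coordinate balls of a fixed size. Take a subordinate partition of unity $\psi_a$ with bounded derivatives. Let $w_a$ be the mollification of $w$ at scale $r$ in the $a$th chart, and let $u=\sum\psi_aw_a$. Then $w_a-w=O(r)$ in $C^1$. Since $\sum\psi_a=1$, it follows that $u-w=O(r)$ in $C^1$ and that $\nabla^2u=\sum\psi_a\nabla^2w_a+O(r)$.

The curvature of $e^{2w}g$ is an affine function of the second derivatives of $w$, and the coefficients of this function are Lipschitz on $M$. Up to an error $O(r)$, the curvature of $e^{2u}g$ at a point is therefore a convex combination of nearby values of the curvature of $e^{2w}g$, translated in the charts. Now fix $r$ small.
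\end{proof}

Define
\[
A=A_g=P+2g .
\]
Eigenvalues, traces and determinants of $A_g$ are taken with respect to $g$ unless another metric is indicated. Consider the conditions
\begin{equation}\label{cone}
A>0,\qquad\det A>1,\qquad J<200 .
\end{equation}
They hold whenever the curvature is small enough. Since $\tr A=J+8$, they confine the eigenvalues of $A$ to the interval $(208^{-3},208)$. Since $\Ric=2P+Jg$, they also imply
\begin{equation}\label{Ricci}
\Ric\ge-12g .
\end{equation}
From now on, $K$ denotes an absolute constant such that \eqref{cone} and $|W|\le1$ imply $|\Rm|\le K$. We also fix $\iota>0$ with two properties. First, $6\iota<\pi/\sqrt K$. Second, if $|\Rm|\le K$, then the exponential map distorts lengths by a factor of at most $\sqrt2$ on the ball of radius $\iota$.

\begin{Definition}
Let $0<\varepsilon<1$. A metric is \emph{$\varepsilon$-admissible} if it satisfies \eqref{cone}, $|W|<\varepsilon$ and $\inj>\iota$.
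\end{Definition}

The injectivity radius depends continuously on the metric \cite{Sa}, so admissibility is an open condition in the $C^\infty$ topology. The next lemma will prevent collapse.

\begin{Lemma}\label{inj}
Suppose $g\le\tilde g\le2g$, and suppose both metrics satisfy $|\Rm|\le K$. If $\inj(g)>\iota$, then $\inj(\tilde g)>\iota$.
\end{Lemma}

\begin{proof}
Otherwise Klingenberg's lemma gives a closed $\tilde g$-geodesic of length at most $2\iota$, through a point $x$, say. Its $g$-length is also at most $2\iota$, so it lies in the closed $g$-ball of radius $\iota$ about $x$. Radial contraction of this ball gives a based null-homotopy through loops of $g$-length at most $4\iota$. These loops have $\tilde g$-length less than $\pi/\sqrt K$, so the homotopy lifts through the exponential map of $\tilde g$ at $x$. The lift of the geodesic is then closed, which is impossible for a radial segment.
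\end{proof}

\section{A Monge--Amp\`ere obstacle problem}\label{MAsec}

This section shows that a small perturbation of an admissible metric is conformal to an admissible metric of nearly the same volume. The main step is the following.

\begin{Proposition}\label{obstacle}
There is an absolute constant $\gamma\in(0,\frac1{100})$ with the following property. Let $g'$ be a metric and let $\eta\colon M\to[0,\gamma]$ be continuous, with
\[
A'>0,\qquad\log\det A'\ge-\eta,\qquad J'<200,\qquad|W'|_2\le\gamma .
\]
Then for each $\sigma>0$ there is a smooth function $w$ such that $e^{2w}g'$ satisfies \eqref{cone} and
\[
0<w\le\gamma,\qquad\|w\|_{L^2(g')}\le\|\eta\|_{L^2(g')}+\sigma .
\]
\end{Proposition}

The proof uses a computation of Simons type for the Schouten tensor; compare \cite{CY}.

\begin{Lemma}\label{Simons}
Let $g$ be a metric with $A>0$. At a maximum point of $J$, let $a_1\le\dots\le a_4$ be the eigenvalues of $A$, and let $\beta\ge4+|W|$. Then at that point
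\begin{equation}\label{S1}
a_1\,\Delta\log\det A\le6\beta^2+c_0|\nabla^2W|,
\end{equation}
where $c_0$ is absolute. If $a_4\ge2\max(a_1,\beta)$, then
\begin{equation}\label{S2}
a_1\,\Delta\log\det A\le6\beta^2+c_0|\nabla^2W|-\tfrac18a_4^2 .
\end{equation}
\end{Lemma}

\begin{proof}
By the Bianchi identity, $\nabla^kP_{kj}=\nabla_jJ$, and $\nabla_iP_{jk}-\nabla_jP_{ik}$ is a contraction of $\nabla W$. Commuting derivatives in an orthonormal eigenbasis for $A$ gives
\[
(\Delta P)_{ii}=\nabla_i\nabla_iJ+\sum_{k\ne i}K_{ik}(a_i-a_k)+O(|\nabla^2W|).
\]
Here $K_{ik}$ is the sectional curvature, so $K_{ik}\ge a_i+a_k-\beta$. Concavity of $\log\det$ gives $\Delta\log\det A\le\sum_ia_i^{-1}(\Delta P)_{ii}$. Since $\nabla^2J\le0$ at the point in question,
\[
\Delta\log\det A\le-\sum_{i<k}K_{ik}\frac{(a_k-a_i)^2}{a_ia_k}+\frac{c_0|\nabla^2W|}{a_1}.
\]
If $K_{ik}<0$, then $a_k\le\beta$ and $K_{ik}\ge-\beta$. So each of the six summands is at least $-\beta^2/a_1$, which proves \eqref{S1}. If $a_4\ge2\max(a_1,\beta)$, then $K_{14}$ and $a_4-a_1$ are both at least $a_4/2$. The summand with $(i,k)=(1,4)$ is then at least $a_4^2/(8a_1)$, which proves \eqref{S2}.
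\end{proof}

\begin{proof}[Proof of Proposition~\ref{obstacle}]
We solve a penalized form of the obstacle problem $\min(w,\log\det A)=0$. For $0<\rho\le\frac14$ and a smooth function $\phi$, consider
\begin{equation}\label{MA}
g=e^{2w}g',\qquad A_g>0,\qquad\log\det A_g=E,\qquad\text{where }E=20\,e^{(\phi-w)/\rho}.
\end{equation}
Every solution has $\det A_g>1$. In the end we take $\phi=0$, with $\rho$ small depending on $g'$ and $\sigma$.

\smallskip\noindent\emph{Step 1: three inequalities.}
At a maximum of $w$, formula \eqref{conf} gives $P_g\ge P'$. As endomorphisms, this says that $A_g\ge e^{-2w}A'+(1-e^{-2w})\,2I$. If the maximum is nonnegative, concavity of $\log\det$ gives
\begin{equation}\label{max}
E\ge-\gamma+(1-e^{-2w})\log16
\end{equation}
at that point. At a nonpositive minimum of $w$ we have, in the same way, $A_g\le e^{-2w}A'$. Since $\tr A'<208$, we have $\log\det A'<4\log52<16$, and so at that point
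\begin{equation}\label{min}
E\le8|w|+16 .
\end{equation}
Finally, let $J_\phi$ be the trace of the Schouten tensor of $e^{2\phi}g'=e^{2(\phi-w)}g$. By \eqref{conf}, and since $\rho\le1$,
\begin{equation}\label{DeltaE}
\Delta_gE=\frac E\rho\left(\Delta_g(\phi-w)+\frac1\rho|d(\phi-w)|_g^2\right)\ge\frac E\rho\left(J-e^{2(\phi-w)}J_\phi\right).
\end{equation}

\smallskip\noindent\emph{Step 2: existence.}
For a large constant $w_1$, the metric $e^{2w_1}g'$ has $A>0$ and $\det A>1$. It therefore solves \eqref{MA} for some smooth function $\phi=\phi_1$. We use the continuity method along $\phi=r\phi_1$, $r\in[0,1]$. At a solution, the linearization of $\log\det A_g-E$ is
\[
v\longmapsto-(A^{-1})^{ij}\nabla_i\nabla_jv+\big(4\tr A^{-1}-8+E/\rho\big)v .
\]
Since $4\tr A^{-1}\ge16e^{-E/4}\ge16-4E$, the coefficient of $v$ is at least $8$. So the linearization is invertible, and the set of $r$ for which a solution exists is open.

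In the rest of this step, constants may depend on $g'$, $\rho$ and $\phi_1$. Inequalities \eqref{max} and \eqref{min} bound $|w|$. Hence they bound $E$, $|W_g|$ and $a_1\le e^{E/4}$. Lemma~\ref{C2} bounds $\nabla w$ and gives $|\nabla^2W_g|\le C(1+a_4)$. If $\max J$ were very large, then at the maximum point \eqref{DeltaE} would give $\Delta_gE>0$, while \eqref{S2} would give $\Delta_gE<0$. So $J$ is bounded. It follows that $w$ is bounded in $C^2$, and that the eigenvalues of $A_g$ lie in a compact subset of $(0,\infty)$.

The equation is now uniformly elliptic, and it is concave as a function of $-\nabla^2w$. The Evans--Krylov theorem \cite[Theorem~17.14]{GT} and Schauder theory bound all derivatives of $w$. Thus \eqref{MA} has a smooth solution with $\phi=0$. From now on $w$ is this solution, and the constants $C$ and $c$ are absolute and independent of $\gamma$ and $\rho$.

\smallskip\noindent\emph{Step 3: pointwise bounds.}
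Since $20e^{|w|/\rho}>8|w|+16$, inequality \eqref{min} shows that $w>0$. If $\max w\ge\gamma$, then \eqref{max} gives $20e^{-\gamma/\rho}\ge\gamma(\log16-1)$, which fails for small $\rho$. So $0<w\le\gamma$, and in particular $|W_g|\le1$. By Lemma~\ref{C2}, if $\gamma$ is small enough then
\[
c_0|\nabla^2W_g|\le C\gamma(1+a_4)\le1+a_4 .
\]

Put $J_+=\max(0,\max J')<200$, and suppose that $\max J\ge200$. At the maximum point, \eqref{DeltaE} gives
\[
\Delta_gE\ge\rho^{-1}E\,(J-J_+)>0,
\]
and Lemma~\ref{Simons} applies with $\beta=5$. Note that $a_4\ge\frac14(J+8)\ge52$. If $a_1\le2$, then \eqref{S2} gives $\frac18a_4^2\le151+a_4$, which is false. If $a_1>2$, then $E=\log\det A>1$, and \eqref{S1} gives
\[
2\rho^{-1}(J-J_+)\le151+a_4\le159+J\le2J .
\]
This forces $\rho\ge1-J_+/200$, which fails for small $\rho$. Hence $J<200$, and $g$ satisfies \eqref{cone}. Lemma~\ref{C2} now gives $|w|_2\le C$.

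\smallskip\noindent\emph{Step 4: the integral bound.}
In this step all operations are taken with respect to $g'$. Let
\[
Z_r=(1-r)A'+rA_g,\qquad T=\int_0^1\cof Z_r\,dr,
\]
where $\cof Z=(\det Z)Z^{-1}$. The eigenvalues of $A'$ and $A_g$ lie between absolute positive constants, so $cg'\le T\le Cg'$. By concavity $\det Z_r\ge e^{-\gamma}$. Hence $\tr\cof Z_r\ge4(\det Z_r)^{3/4}\ge3$, and $\tr T\ge3$.

Write $(d^\nabla Z)_{ijk}=\nabla_iZ_{jk}-\nabla_jZ_{ik}$. Expressing the cofactor as an alternating sum, as in \cite{Re}, shows that $\operatorname{div}\cof Z=Z*Z*d^\nabla Z$. Now $d^\nabla A'$ is a contraction of $\nabla W'$, and
\begin{equation}\label{diff}
A_g-A'=-\nabla^2w+dw\otimes dw-\tfrac12|dw|^2g'+2(e^{2w}-1)g' .
\end{equation}
Since $d^\nabla\nabla^2w=\Rm*\nabla w$ and $|w|_2\le C$, it follows that
\begin{equation}\label{div}
|\operatorname{div}T|\le C(\gamma+|\nabla w|).
\end{equation}

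Consider the set where $w>\sqrt\rho$. For small $\rho$ we have $E\le20e^{-1/\sqrt\rho}\le w$ there, so
\[
\langle T,A_g-A'\rangle={\det}_{g'}A_g-{\det}_{g'}A'\le e^{8w+E}-(1-\eta)\le10w+\eta .
\]
The last term of \eqref{diff} contributes at least $12w$ to the left side. Therefore, on this set,
\[
-T^{ij}\nabla_i\nabla_jw+2w\le\eta+C|\nabla w|^2 .
\]
Multiply by $v=\max(w-\sqrt\rho,0)$ and integrate by parts. Using \eqref{div} and $v\le w\le\gamma$, we find
\[
c\|\nabla v\|_{L^2}^2+2\|v\|_{L^2}^2\le\|\eta\|_{L^2}\|v\|_{L^2}+C\gamma\big(\|\nabla v\|_{L^2}^2+\|v\|_{L^2}^2\big).
\]
For $\gamma$ small this gives $\|v\|_{L^2}\le\|\eta\|_{L^2}$. Hence $\|w\|_{L^2}\le\|\eta\|_{L^2}+\sqrt{\rho\Vol(g')}$, and we take $\rho$ small.
\end{proof}

For a metric $\bar g$, write $\nu(\bar g)=\Vol(\bar g)^{1/2}$. For a tensor $k$, let $k^*(x)$ be the maximum of $|k|_{2,\bar g}$ over the closed unit $\bar g$-ball about $x$.

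\begin{Proposition}\label{repair}
For each $\varepsilon\in(0,1)$ there are $\theta,\Lambda>0$, depending only on $\varepsilon$, with the following property. Let $\bar g$ be $\varepsilon$-admissible, and let $k$ be a smooth symmetric tensor with
\[
|k|_{2,\bar g}\le\theta,\qquad|W_{\bar g+k}|_{2,\bar g+k}\le\gamma/2 .
\]
Then for each $\sigma>0$ there is an $\varepsilon$-admissible metric $\bar g^+$, conformal to $\bar g+k$, such that
\[
\bar g<\bar g^+\le2\bar g,\qquad\nu(\bar g^+)\le\nu(\bar g)+\Lambda\|k^*\|_{L^2(\bar g)}+\sigma .
\]
\end{Proposition}

\begin{proof}
Let $p_t$ be the solution to the heat equation of $\bar g$ with initial value $k^*$. With absolute constants, we have
\begin{equation}\label{heat}
-\Delta p_1\le100\,p_1,\qquad|k|_2\le Cp_1,\qquad|p_1|_2\le Cp_2,\qquad\|p_2\|_{L^q}\le\|k^*\|_{L^q}\quad(q=2,\infty).
\end{equation}
The first inequality follows from \eqref{Ricci} and the Li--Yau estimate \cite{LY}. In dimension four, with $\Ric\ge-12g$, that estimate gives $|\nabla\log p|^2-2\partial_t\log p\le8/t+136$. The second holds because $k^*\ge|k|_2(x)$ on the unit ball about $x$, and the heat kernel at time one gives this ball a mass of at least $c$ \cite{LY}. For the third, use harmonic coordinates of a fixed size, in which $\bar g$ is bounded in $C^{1,\alpha}$ \cite{JK}. Schauder estimates bound $|p_1|_2(x)$ by the supremum of $p$ on $B_1(x)\times[\frac12,1]$, and the Harnack inequality bounds that supremum by $Cp_2(x)$. The fourth is the contractivity of the heat semigroup.

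Let $s=Np_1$ and $g'=e^{2s}(\bar g+k)$. We choose $N\ge1$ first and $\theta$ afterwards. By \eqref{heat} we have $|s|_2\le CN\theta$, so $s$ may be assumed as small in $C^2$ as we wish. The curvatures of $\bar g+k$ and $\bar g$ differ by at most $C|k|_2$, and so do the two Laplacians of $s$. By \eqref{conf} and \eqref{heat},
\[
e^{2s}J'<200+100s+C|k|_2,\qquad e^{2s}|W'|<\varepsilon+C|k|_2,\qquad g'\ge e^{2s}(1-|k|)\bar g .
\]
Since $|k|_2\le Cs/N$ and $e^{2s}\ge1+2s$, we can fix $N=N(\varepsilon)$ so that
\[
J'<200,\qquad|W'|<\varepsilon,\qquad g'\ge\bar g .
\]

The eigenvalues of $A'$ differ from those of $A_{\bar g}$ by at most $C(|k|_2+|s|_2)\le CNp_2$, and the eigenvalues of $A_{\bar g}$ exceed $208^{-3}$. For small $\theta$ it follows that $A'>0$ and $\log\det A'\ge-\eta$, where $\eta=CNp_2$. We may also take $\eta\ge|k|+s$. Decreasing $\theta$ gives $\eta\le\gamma$ and $|W'|_2\le\gamma$.

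Now let $\bar g^+=e^{2w}g'$, where $w$ is given by Proposition~\ref{obstacle} with a small $\sigma'$ in place of $\sigma$. This metric satisfies \eqref{cone}. Since $0<w\le\gamma$, it also satisfies $|W|<\varepsilon$ and $\bar g<\bar g^+\le2\bar g$. By Lemma~\ref{inj} it is $\varepsilon$-admissible. Finally, $(d\mu_{\bar g^+}/d\mu_{\bar g})^{1/2}\le1+C(w+\eta)$, so the triangle inequality in $L^2$ gives
\[
\nu(\bar g^+)\le\nu(\bar g)+C\|\eta\|_{L^2}+C\sigma'\le\nu(\bar g)+CN\|k^*\|_{L^2}+C\sigma' .\qedhere
\]
\end{proof}

\section{Bach flow on closed four-manifolds}\label{mainsec}

\subsection{Long-time existence}

\begin{Theorem}\label{main}
Let $(M,h)$ be a closed connected Riemannian four-manifold of volume one, and let $\omega>0$. There are a smooth family of metrics $g(t)$, $t\in[0,\infty)$, and a smooth function $f$ on $M\times[0,\infty)$ such that
\[
\partial_tg=B+fg,\qquad g(0)=h,\qquad\Vol(g(t))=1 .
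\]
Outside a locally finite union of time intervals of total length less than $\omega$, we have $f=\frac1{12}\Delta S$. Moreover, there is a function $\lambda(t)$ with
\[
C^{-1}\le\lambda(t)\le C\exp\big(c\sqrt{\W(h)\,t}\,\big)
\]
such that the metrics $\hat g=\lambda(t)g(t)$ satisfy
\[
|\nabla^m\Rm|\le C_m\quad(m\ge0),\qquad\inj\ge C^{-1},\qquad\hat g\ge C^{-1}h
\]
for all $t$. The constant $c$ is absolute, and $C$ and $C_m$ do not depend on $t$.
\end{Theorem}

The construction carries two conformally related metrics. One is admissible and records the volume spent so far. The other is a regularization of it, and is the one that flows. Let $\delta$ be given by Lemma~\ref{time} for the curvature bound $K+1$, and let $\ell=\ell(10)$ be given by Lemma~\ref{Bach}. Given constants $\varepsilon$ and $L$, call $(g,\bar g)$ a \emph{good pair} if
\begin{itemize}\itemsep=0pt
\item $\bar g$ is $\varepsilon$-admissible, and $\bar g=e^{2w}g$ with $|w|<1$;
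\item $|\Rm_g|<K+1$, and $|\nabla^i\Rm_g|<L$ for $i\le\ell$.
\end{itemize}

\begin{Lemma}\label{step}
There are absolute constants $\varepsilon$, $L$, $b_*$, $C$ and $C_m$ with the following property. Let $(g,\bar g)$ be a good pair, let $g(\tau)$ be the solution to \eqref{BH} starting at $g$, and put $b=\|B_g\|_{H^5(g)}$. Then for each $\sigma>0$ there is a good pair $(g^+,\bar g^+)$ such that
\begin{itemize}\itemsep=0pt
\item $g^+=e^{2u}g(\delta)$, with $\|u\|_{C^m(g(\delta))}\le C_m$ for all $m$;
\item $\bar g<\bar g^+\le C\bar g$;
\item if $b\le b_*$, then $\nu(\bar g^+)\le\nu(\bar g)+Cb+\sigma$.
\end{itemize}
\end{Lemma}

\begin{proof}
We choose $\varepsilon$, $L$ and $b_*$ in that order. By Lemma~\ref{time}, the metrics $g(\tau)$, $0\le\tau\le\delta$, have bounded curvature and are uniformly equivalent to $\bar g$. Their unit balls therefore have volume bounded below, so their injectivity radii are bounded below \cite{CGT}. All derivatives of the curvature of $g(\delta)$ are bounded as well. None of these bounds depends on $\varepsilon$ or $L$.

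\smallskip\noindent\emph{Choice of $\varepsilon$.}
Suppose that $\bar g+k$ is conformal to $g(\delta)$ and that $|k|_{2,\bar g}\le\varepsilon\le\frac12$. Then $|W_{\bar g+k}|\le C\varepsilon$, and so $|W_{g(\delta)}|\le C\varepsilon$. Interpolation with the bound on $\nabla^3W_{g(\delta)}$ gives $|W_{g(\delta)}|_2\le C\varepsilon^{1/3}$. The two metrics are uniformly equivalent and have bounded curvature, so Lemma~\ref{C2} gives $|W_{\bar g+k}|_2\le C\varepsilon^{1/3}$. Fix $\varepsilon$ so that this is at most $\gamma/2$. Let $\theta$ and $\Lambda$ be the corresponding constants of Proposition~\ref{repair}.

\smallskip\noindent\emph{Choice of $L$.}
The new pair will be built in one of two ways.

(i) Take $g^+=\bar g^+=Rg(\delta)$. For a large absolute constant $R$, this metric is $\varepsilon$-admissible and exceeds $\bar g$.

(ii) Suppose we are given an $\varepsilon$-admissible metric $\bar g^+=e^{2\bar u}g(\delta)$ with $\bar g<\bar g^+\le2\bar g$. Then $|\bar u|\le C$, so $|\bar u|_2\le C$ by Lemma~\ref{C2}. Let $u$ be the regularization of $\bar u$ given by Lemma~\ref{mollify}, and take $g^+=e^{2u}g(\delta)$. Then $|\bar u-u|<1$ and $|\Rm_{g^+}|<K+1$.

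In both cases, all derivatives of $u$ and of the curvature of $g^+$ are bounded by constants that do not depend on $L$. Fix $L$ larger than the resulting bounds for $\nabla^i\Rm_{g^+}$, $i\le\ell$. Both constructions then produce good pairs with the first two properties.

\smallskip\noindent\emph{Choice of $b_*$.}
Let $\varphi(\tau)=\frac1{12}\int_0^\tau\Delta S\,d\tau'$. Then $\partial_\tau\big(e^{-\varphi}g(\tau)\big)=e^{-\varphi}B$. Hence $g(\delta)$ is conformal to $\bar g+k$, where
\[
k=e^{2w}\tilde k,\qquad\tilde k=\int_0^\delta e^{-\varphi}B\,d\tau .
\]
By Lemma~\ref{Bach}, both $\varphi$ and $\partial_\tau g$ are bounded together with their first five derivatives. So \eqref{B1} gives $\|\tilde k\|_{H^5(g)}\le Cb$. By Lemma~\ref{C2} we have $|w|_2\le C$, so $|k|_{2,\bar g}\le C|\tilde k|_{2,g}$. The local Sobolev embedding $H^5\subset C^2$ now gives
\[
k^*(x)^2\le C\int_{B_4(x)}\sum_{i\le5}|\nabla^i\tilde k|^2\,d\mu_g ,
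\]
where the ball is taken with respect to $g$. Such balls have bounded volume, so integrating in $x$ yields
\[
\|k^*\|_{L^\infty}+\|k^*\|_{L^2}\le Cb .
\]
Fix $b_*$ so that $Cb_*\le\min(\varepsilon,\theta)$. If $b\le b_*$, then Proposition~\ref{repair} applies, and we use its metric $\bar g^+$ in (ii). This gives the third property. If $b>b_*$, we use (i).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
We first construct a Bach flow $\hat g(\tau)$ without the volume constraint. It passes through metrics $g_j=\hat g(\tau_j)$ that belong to good pairs $(g_j,\bar g_j)$. Write
\[
\nu_j=\nu(\bar g_j),\qquad b_j=\|B_{g_j}\|_{H^5(g_j)}.
\]
Start at $\tau_0=0$, taking $g_0=\bar g_0$ to be a constant multiple of $h$ so large that the pair is good and $b_0\le1$.

Given $(g_j,\bar g_j)$, run \eqref{BH} from $g_j$ for time $\delta$. Let $g_j(\delta)$ be the resulting metric, and let $D_j$ be the decrease in Weyl energy. Apply Lemma~\ref{step} with $\sigma=2^{-j-1}$ to obtain $g^+=e^{2u}g_j(\delta)$ and $\bar g^+=e^{2w^+}g^+$. The metrics $e^{2ru}g_j(\delta)$, $0\le r\le1$, are uniformly equivalent to $\bar g_j$, and all derivatives of their curvature obey absolute bounds. By \eqref{B2} and conformal covariance, they also satisfy $\|B\|_{H^5}\le C\sqrt{D_j}$.

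Continue $\hat g$ by applying Lemma~\ref{transition} to $g_j(\delta)$ and $u$, over a time $\zeta_j$. Call the final metric $g_{j+1}$, and set $\bar g_{j+1}=e^{2w^+}g_{j+1}$. As $\zeta_j\to0$, these two metrics converge smoothly to $g^+$ and $\bar g^+$. The conditions defining a good pair are open, so we can choose $\zeta_j$ small enough that:
\begin{itemize}\itemsep=0pt
\item the pair $(g_{j+1},\bar g_{j+1})$ is good, and $\bar g_j<\bar g_{j+1}\le C\bar g_j$;
\item during the transition, $\hat g$ is uniformly equivalent to $\bar g_j$, and $|\nabla^m\Rm|\le C_m$ for $m\le j$;
\item during the transition, $\|B\|_{H^5}\le C\sqrt{D_j}+2^{-j-1}$;
\item $\nu_{j+1}\le\nu(\bar g^+)+2^{-j-1}$.
\end{itemize}
Since $\tau_{j+1}\ge\tau_j+\delta$, this defines $\hat g$ on $[0,\infty)$. It is smooth, because it solves \eqref{BH} on both sides of every junction. Setting $D_{-1}=0$, we have
\begin{equation}\label{rec}
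b_j\le C\sqrt{D_{j-1}}+2^{-j},\qquad\nu_j\le\nu_{j+1}\le C\nu_j,\qquad\nu_{j+1}\le\nu_j+Cb_j+2^{-j}\quad\text{if }b_j\le b_* .
\end{equation}
Admissibility gives $\nu_j\ge c$. The Weyl energy is nonnegative and nonincreasing along $\hat g$, so
\begin{equation}\label{sum}
\sum_jD_j\le\W(h).
\end{equation}

Now define $g(t)$ by \eqref{normalize}. Put $\lambda=V^{1/2}$, and let $t_j$ be the time corresponding to $\tau_j$. On $[\tau_j,\tau_{j+1}]$ the function $\lambda$ is comparable to $\nu_j$, so
\begin{equation}\label{tn}
t_n\ge c\sum_{j<n}\nu_j^{-2}.
\end{equation}
It remains to show that $t_n\to\infty$. By \eqref{rec} and \eqref{sum}, we have $\sum b_j^2\le C(1+\W(h))$. So at most $C(1+\W(h))$ indices have $b_j>b_*$, and each of them increases $\log\nu_j$ by at most $C$. Every other index increases it by at most $C\sqrt{D_{j-1}}/\nu_j+C2^{-j}$. By the Cauchy--Schwarz inequality, \eqref{sum} and \eqref{tn},
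\begin{align}
\log\frac{\nu_n}{\nu_0}&\le C\big(1+\W(h)\big)+C\Big(\sum_{j<n}D_{j-1}\Big)^{1/2}\Big(\sum_{j<n}\nu_j^{-2}\Big)^{1/2}\nonumber\\
&\le C\big(1+\W(h)\big)+C\sqrt{\W(h)\,t_n}.\label{growth}
\end{align}
If the sequence $t_n$ were bounded, then $\nu_n$ would be bounded by \eqref{growth}, and $t_n$ would diverge by \eqref{tn}. Hence $t_n\to\infty$, and $g(t)$ is defined for all $t\ge0$. Inequality \eqref{growth} also gives the bound on $\lambda$.

On $[\tau_j,\tau_{j+1}]$, the metric $\hat g$ has bounded curvature and is uniformly equivalent to the admissible metric $\bar g_j\ge\bar g_0$. This gives the lower bounds for $\hat g$ and for its injectivity radius. For each fixed $m$, the choice of $\zeta_j$ and Lemma~\ref{Bach} bound $\nabla^m\Rm$ uniformly on all but finitely many of these intervals, and the remaining intervals form a compact set. Finally, $g$ solves \eqref{BH} except during the transitions. The $j$th transition has length at most $C\zeta_j$ in the variable $t$, so their total length can be made less than $\omega$.
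\end{proof}

\subsection{Limiting behavior}

The first part of the next theorem describes limits at the scale selected by the construction. The second part applies at every scale and after any conformal change.

\begin{Theorem}\label{limits}
Let $g$ and $\lambda$ be as constructed in the proof of Theorem~\ref{main}.
\begin{itemize}\itemsep=2pt
\item[\rm(a)] For any $t_i\to\infty$ and $x_i\in M$, a subsequence of $(M,\lambda(t_i)g(t_i),x_i)$ converges in the pointed smooth topology to a complete Bach-flat four-manifold of bounded geometry, with Weyl energy at most $\W(h)$. Either $\lambda$ is bounded and every such limit is a Bach-flat metric on $M$, or $\lambda\to\infty$ and every such limit is noncompact.
\item[\rm(b)] There is a set $Z\subset[0,\infty)$ of finite measure such that $\int_M|B|\,d\mu\to0$ as $t\to\infty$ outside $Z$. Consequently, suppose that $t_i\to\infty$ with $t_i\notin Z$, that $U$ is a four-manifold, and that $\Phi_i\colon U\to M$ are embeddings. If metrics conformal to $\Phi_i^*g(t_i)$ converge in $C^4_{\rm loc}$ to a metric on $U$, then that metric is Bach-flat.
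\end{itemize}
\end{Theorem}

\begin{proof}
The bounds in Theorem~\ref{main} give smooth subconvergence by the Cheeger--Gromov theorem, and the energy bound passes to the limit. By \eqref{B1} and the choice of $\zeta_j$, on $[\tau_j,\tau_{j+1}]$ we have
\[
\|B_{\hat g}\|_{L^2}\le C\big(b_j+\sqrt{D_j}\big)+2^{-j},
\]
which tends to zero. So the limits are Bach-flat. The function $\lambda$ is comparable to the nondecreasing sequence $\nu_j$, so it is either bounded or tends to infinity. Since $\hat g$ has bounded geometry and volume $\lambda^2$, its diameter is bounded in the first case and tends to infinity in the second. This proves (a).

For (b), put $F(t)=\int_M|B|\,d\mu$. By \eqref{L1}, we have $\int_0^\infty F^2\,dt\le\W(h)/4$. Choose a positive increasing function $\psi\to\infty$ with $\int_0^\infty\psi F^2\,dt<\infty$, and let $Z=\{\psi F^2\ge1\}$. Then $Z$ has finite measure and $F\le\psi^{-1/2}$ outside $Z$. The last assertion follows because the density $|B|\,d\mu$ is conformally invariant.
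\end{proof}

\section{Comparison with other flows}\label{compsec}

For a locally homogeneous solution to \eqref{flow} with $f$ constant in space, the volume constraint forces $f=0$. This is the equation analyzed in \cite{He}. Many of the solutions found there collapse as $t\to\infty$. Theorem~\ref{main} shows that, for arbitrary data and a suitable gauge, collapse and curvature concentration are both postponed to infinite time, and it bounds their rate. The noncompact limits in Theorem~\ref{limits}(a) may be flat, and we make no assertion that $M$ itself carries a Bach-flat metric.

The short intervals on which $f\ne\frac1{12}\Delta S$ play a role like that of surgeries for Ricci flow. Here, however, the solution remains smooth and the manifold is unchanged. The conformal class moves by an arbitrarily small amount, and the Weyl energy continues to be monotone.

Among conformally invariant energies, Yang--Mills flow in dimension four exists for all time on a fixed background metric, by a theorem of Waldron \cite{Wa}. Harmonic map flow from a surface can blow up in finite time \cite{CDY}, which motivated the conformal modification in \cite{Pa}. In both settings the conformal structure of the domain is fixed. For Bach flow it is the unknown, so the curvature of the gauge and the possibility of collapse must be controlled as well. That control is provided by Proposition~\ref{obstacle} and Lemma~\ref{inj}. The gauge constructed here involves choices, and we do not know whether a single local formula for $f$ gives the same conclusions.

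\end{document}
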